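\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathrsfs,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\hn}{{\mathcal H}^{N-1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Om}{\Omega}
\newcommand{\Es}{{\mathcal E}}
\newcommand{\Cs}{{\mathcal C}}
\newcommand{\As}{{\mathcal A}}
\newcommand{\Ts}{{\mathcal T}}
\newcommand{\Ws}{{\mathscr W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\sm}{\setminus}

\title[Strong quasi-static evolutions in every dimension]
{Quasi-static evolutions of brittle fractures \\ are strong solutions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
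We prove that, in every space dimension, the crack of any quasi-static evolution in the
sense of Francfort and Larsen is closed up to a set of zero area. For smooth data this holds
up to the Dirichlet boundary. In particular the limits of Ambrosio-Tortorelli evolutions are
strong solutions of the scalar Francfort-Marigo model.
\end{abstract}
\maketitle
{\small \tableofcontents}

\section{Introduction}

The variational model of Francfort and Marigo \cite{FM} describes the growth of a brittle
crack under a time dependent boundary displacement $g(t)$. In the case of generalized
antiplanar shear, the body is an open set $\Om\subseteq\R^N$, the displacement $u$ is scalar,
and the energy associated with a crack $K$ is
\begin{equation}\label{energy}
\int_{\Om\sm K}|\nabla u|^2\,dx+\hn(K).
\end{equation}
A {\it strong solution} is a map $t\mapsto(u(t),K(t))$, with $K(t)$ closed, such that:
\begin{itemize}
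\item[(1)] the crack never heals;
\item[(2)] at each time, \eqref{energy} cannot be lowered by enlarging the crack and changing
the displacement;
\item[(3)] the variation of \eqref{energy} equals the work of the boundary displacement.
\end{itemize}

Dal Maso and Toader \cite{DT} constructed such evolutions for $N=2$, within the class of cracks
with a bounded number of components. Francfort and Larsen \cite{FL} removed both restrictions by
passing to a weak formulation in $SBV$, later extended to nonlinear elasticity in \cite{DFT}.
Weak solutions are also what approximation schemes produce. This was shown by Giacomini \cite{G}
for the Ambrosio-Tortorelli functional, and recently by Duong and Friedrich \cite{DF} for
eigenfracture. The crack $\Gamma(t)$ of a weak solution is only a rectifiable set of finite
measure. Nothing in these constructions prevents it from being dense, in which case there would
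be no open region of sound material.

For a single minimization, the equivalence of the weak and strong formulations is the theorem of
De Giorgi, Carriero and Leaci \cite{DCL}, which rests on a lower bound for the density of the jump
set. Along a time discretization this bound can be applied at each step, but only away from the
previous crack, so that it gives no information as the time step vanishes. The closest result to
ours is due to Babadjian and Giacomini \cite{BG}. By a planar geometric argument they obtain a
density bound which is uniform in the time step, and hence the existence of a strong solution
for $N=2$.

We prove here that {\it for every $N\ge2$, every weak solution is strong}. More precisely, if
$K(t)$ is the support of the restriction of $\hn$ to $\Gamma(t)$, then
$$
\hn(K(t)\sm\Gamma(t))=0\qquad\mbox{for all }t.
$$
Inside $\Om$ this requires no additional assumption. For $C^2$ data it holds up to the Dirichlet
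boundary. We also show that, for every $\alpha>0$, the crack has area at least $r^{N-1+\alpha}$
in small cubes of size $r$ centered on $K(t)$. The same bound holds for the time discrete scheme,
uniformly in the time step.

The following heuristic count indicates the role of the dimension. In the plane, a short crack
misses most circles. For $N\ge3$, a crack of small area $m$ may cross every sphere and enclose
about $m\rho^{2-N}$ channels of thickness $\rho$. By stability, the energy which these channels
transmit at a given time is at most their cross section $m\rho$. However the load which they
receive changes with time, and each independent load could pay for new crack. The product of the
two numbers is $m^2\rho^{3-N}$, which is unbounded as $\rho\to0$ when $N\ge4$. Thus counting
degrees of freedom does not suffice.

Our proof has two parts. The energy balance shows that the evolution is close to a sequence of
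$n$ minimizations, with total error $O(n^{-1/2})$. We then show that $n$ almost minimizing steps
cannot produce a crack of low density $m$, even if $n$ is an arbitrarily large power of $1/m$
(Theorem \ref{key}). Here the loads on the thick parts of the body are handled by orthogonality in
time. All the loads on the channels are dominated, through the maximum principle, by a single
positive one. By adding absorption terms at finer and finer scales, we transfer them back to the
thick parts with a smaller intensity, and we iterate. This is done along a tree of cubes through
which the crack can be reached from the sound material. The tree is inspired by the constructions
of accessible boundaries in \cite{KNN,Az}.

Section \ref{prel} collects the notation and some known tools, and Section \ref{results} contains
the statements. In Section \ref{closed} we reduce them to Theorem \ref{key}. The geometric and
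the linear estimates needed for this theorem are established in Sections \ref{tree} and
\ref{linear}, and its proof is given in Section \ref{proofkey}.

\section{Notation and Preliminaries}\label{prel}

{\it Basic notation.}
\begin{itemize}
\item[-] $\Om\subseteq\R^N$, $N\ge2$, is bounded, open and Lipschitz, $\partial_D\Om$ is relatively
open in $\partial\Om$, and $\Om':=\R^N\sm(\partial\Om\sm\partial_D\Om)$;
\item[-] $Q(x,r):=x+\,]-r,r[^N$ and $Q_r:=Q(0,r)$; all cubes are parallel to the axes;
\item[-] $E^{(1)}$ is the set of points of density one of $E$, and $\partial^*E$ is its essential
boundary;
\item[-] $(v)_X$ is the mean of $v$ on $X$;
\item[-] inclusions involving cracks and jump sets are meant up to $\hn$-null sets.
\end{itemize}

\vskip10pt
{\it Special functions of bounded variation.}
We refer to \cite{AFP} and \cite[Section 2]{DFT}. We denote by $GSBV^2$ the space of all
$w\in GSBV$ with $\nabla w\in L^2$ and $\hn(S_w)<\infty$, where $S_w$ is the set of points at which
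$w$ has no approximate limit. It is a vector lattice. If $\hn(\Gamma)<\infty$, Ambrosio's theorem
implies that the constraints $w\in GSBV^2$, $S_w\subseteq\Gamma$ are preserved under $L^2$
convergence of $w$ and $\nabla w$. For such $w$ and every Borel set $X$, the coarea formula gives
\begin{equation}\label{coarea}
\int_\R\hn(X\cap\partial^*\{w>t\}\sm\Gamma)\,dt=\int_X|\nabla w|\,dx.
\end{equation}

\vskip10pt
{\it Quasi-static evolutions.}
Let $g\in W^{1,1}([0,1];H^1(\R^N))$. Let $AD(g(t))$ be the set of all $z\in GSBV^2(\Om')$ with
$z=g(t)$ a.e. outside $\Om$. Thus $S_z$ includes the part of $\partial_D\Om$ where the boundary
condition fails. A {\it quasi-static evolution} is a map $t\mapsto(u(t),\Gamma(t))$, where
$\Gamma(t)\subseteq\Om\cup\partial_D\Om$ is rectifiable with finite measure, $u(t)\in AD(g(t))$ and
$S_{u(t)}\subseteq\Gamma(t)$. Setting $\Es(t):=\int_\Om|\nabla u(t)|^2+\hn(\Gamma(t))$, we require:
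\begin{itemize}
\item[(a)] $\Gamma(s)\subseteq\Gamma(t)$ for $s\le t$;
\item[(b)] $\Es(0)\le\int_\Om|\nabla z|^2+\hn(S_z)$ for all $z\in AD(g(0))$;
\item[(c)] $\int_\Om|\nabla u(t)|^2\le\int_\Om|\nabla z|^2+\hn(S_z\sm\Gamma(t))$ for all $t$ and all
$z\in AD(g(t))$;
\item[(d)] $\Es(t)=\Es(0)+2\int_0^t\int_\Om\nabla u(\tau)\cdot\nabla\dot g(\tau)\,dx\,d\tau$ for all $t$.
\end{itemize}
If $g$ is bounded in $L^\infty$, such evolutions exist by \cite{FL}, and the limits of
Ambrosio-Tortorelli evolutions obtained in \cite[Theorem 3.2]{G} are of this kind. These papers use
competitors in $SBV$, which is equivalent by truncation.

An {\it incremental evolution} is defined only at the nodes $0=\tau_0<\tau_1<\dots$ of a
subdivision of $[0,1]$. Starting from $\Gamma(\tau_{-1}):=\emptyset$, the function $u(\tau_j)$
minimizes $\int_\Om|\nabla z|^2+\hn(S_z\cup\Gamma(\tau_{j-1}))$ in $AD(g(\tau_j))$, and
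$\Gamma(\tau_j):=\Gamma(\tau_{j-1})\cup S_{u(\tau_j)}$. It satisfies (a), (b) and (c) at the nodes.

\vskip10pt
{\it Hausdorff content.}
Let $h(E)$ be the infimum of $\sum_kl_k^{N-1}$ over all countable coverings of $E$ by cubes of
sides $l_k$. Then $h\le C\hn$, and $h$ and $\hn$ have the same null sets. If $\Gamma$ is
rectifiable, then projecting pieces of Lipschitz graphs we get
\begin{equation}\label{posdens}
\liminf_{r\to0}r^{1-N}h(\Gamma\cap Q(y,r))>0\qquad\mbox{for $\hn$-a.e. }y\in\Gamma.
\end{equation}
We will use the following form of the classical boxing inequality.

\begin{lemma}\label{boxing}
If $E$ has finite perimeter and $|Q\sm E|\ge c|Q|$ for an open cube $Q$ and some $c\in\,]0,1[$, then
$h(E^{(1)}\cap Q)\le C(N,c)\,\hn(Q\cap\partial^*E)$.
\end{lemma}

\begin{proof}
Consider the maximal dyadic subcubes of $Q$ in which the volume fraction of $E$ exceeds $1-c$. Their
closures cover $E^{(1)}\cap Q$. In their parents the fraction lies between $2^{-N}(1-c)$ and $1-c$.
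It suffices to apply the relative isoperimetric inequality in the maximal parents.
\end{proof}

{\it A maximal inequality.}
If $v_1,\dots,v_n$ are orthogonal in $L^2(\R^N;\R^d)$, the Rademacher-Menshov inequality
(see \cite{KS}) states that
\begin{equation}\label{RM}
\int\max_{k\le n}\Big|\sum_{i\le k}v_i\Big|^2dx\le C\log^2(2n)\sum_{i\le n}\int|v_i|^2dx.
\end{equation}

\section{The Main Results}\label{results}

In order to reach the Dirichlet boundary we use the assumption
\begin{equation}\label{smooth}
\partial_D\Om\mbox{ is of class }C^2,\qquad g\in W^{1,1}([0,1];C^2_b(\R^N)).
\end{equation}
We set $\Om_*:=\Om\cup\partial_D\Om$ if \eqref{smooth} holds, and $\Om_*:=\Om$ otherwise. The sets
$$
K(t):=\{x\in\Om_*:\hn(\Gamma(t)\cap Q(x,r))>0\mbox{ for all }r>0\}
$$
are closed in $\Om_*$, increase with $t$, and contain $\hn$-almost all of $\Gamma(t)\cap\Om_*$.

\begin{theorem}\label{main}
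Let $N\ge2$, and let $t\mapsto(u(t),\Gamma(t))$ be any quasi-static evolution. Then for all
$t\in[0,1]$
$$
\hn(K(t)\sm\Gamma(t))=0,
$$
and $u(t)$ is harmonic in the open set $\Om\sm K(t)$.

If \eqref{smooth} holds, then $t\mapsto(u(t),K(t))$ is a strong solution. That is, it is a
quasi-static evolution with $K(t)$ closed in $\Om\cup\partial_D\Om$, we have $u(t)=g(t)$ on
$\partial_D\Om\sm K(t)$, and
$$
\int_{\Om\sm K(t)}|\nabla u(t)|^2\,dx+\hn(K(t))\le\int_{\Om\sm K}|\nabla v|^2\,dx+\hn(K)
$$
for all $K\supseteq K(t)$ closed in $\Om\cup\partial_D\Om$ and all $v\in H^1(\Om\sm K)$ with $v=g(t)$
on $\partial_D\Om\sm K$.
\end{theorem}

In particular, under \eqref{smooth} strong solutions exist in every dimension, and the limit
evolutions of \cite{G} are strong solutions. The proof uses the following estimate.

\begin{theorem}\label{density}
Let $\alpha\in\,]0,1[$ and let $H\subseteq\Om_*$ be compact. There is $\bar r>0$, depending only on
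$\alpha$, $H$, $\Om$, $\partial_D\Om$ and $g$, such that for every quasi-static or incremental
evolution, and at every time,
$$
\hn(\Gamma(t)\cap Q(x,r))\ge r^{N-1+\alpha}\qquad\mbox{for all }x\in K(t)\cap H,\ r\le\bar r.
$$
The same bound holds with $h$ in place of $\hn$.
\end{theorem}

By a covering argument, $K(t)\cap H$ therefore has Minkowski dimension at most $N-1$. Moreover
$\bar r$ does not depend on the subdivision. Hence, whenever the area measures of a sequence of
incremental cracks converge weakly$^*$ in $\Om_*$ to that of $\Gamma(t)$, their supports converge to
$K(t)$ in $\Om_*$ in the sense of Kuratowski.

\section{Closedness of the crack}\label{closed}

Let us fix a quasi-static or incremental evolution and a time $\bar t$. In the incremental case the
evolution is always evaluated at nodes. In this section $\|\cdot\|$ and $(\cdot,\cdot)$ refer to
$L^2(\Om;\R^N)$. Taking $z=u(t)-w$ in (c), we get for all $w\in AD(0)$
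\begin{equation}\label{stab}
2(\nabla u(t),\nabla w)\le\|\nabla w\|^2+\hn(S_w\sm\Gamma(t)).
\end{equation}
Replacing $w$ by its multiples gives
$|(\nabla u(t),\nabla w)|\le\|\nabla w\|\,\hn(S_w\sm\Gamma(t))^{1/2}$.

\begin{lemma}\label{steps}
For every $n\ge8$ there exist times $0=t_1\le\dots\le t_n=\bar t$ and numbers $\varepsilon_i\ge0$ with
$\sum_i\varepsilon_i\le C(g)n^{-1/2}$ such that the following holds. Let $u_i:=u(t_i)$,
$\Gamma_i:=\Gamma(t_i)$, $\Gamma_0:=\emptyset$ and $\Sigma_i:=\Gamma_i\sm\Gamma_{i-1}$. Then for all
$w\in AD(0)$
\begin{equation}\label{almostmin}
\hn(\Sigma_i\sm S_{u_i-w})\le3\|\nabla w\|^2+2\hn(S_w\sm\Gamma_i)+\varepsilon_i.
\end{equation}
\end{lemma}

\begin{proof}
Let $s\le t$, $\Delta:=\int_s^t\|\nabla\dot g\|\,d\tau$, $\Sigma:=\Gamma(t)\sm\Gamma(s)$ and
$a:=\hn(\Sigma)$. We have
\begin{equation}\label{upper}
\Es(t)\le\Es(s)+2\int_s^t(\nabla u(\hat\tau),\nabla\dot g(\tau))\,d\tau+\Delta^2.
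\end{equation}
For a quasi-static evolution this follows from (d), with $\hat\tau=\tau$. For an incremental one,
$\hat\tau$ is the last node before $\tau$, and we test the $j$-th problem with
$u(\tau_{j-1})+g(\tau_j)-g(\tau_{j-1})$. Since $\|\nabla u(t)\|\le\|\nabla g(t)\|$ by (c), it follows
from (b) and \eqref{upper} that $\Es\le C(g)$.

For $\tau\in[s,t]$, the function $v:=u(\tau)-u(t)+g(t)-g(\tau)$ belongs to $AD(0)$, and
$S_v\subseteq\Gamma(t)$. By \eqref{stab} at the times $t$ and $\tau$ we get
$\|\nabla v\|\le a^{1/2}+\Delta$, so that $\|\nabla u(\tau)-\nabla u(t)\|\le a^{1/2}+2\Delta$.
Now let $z:=u(t)-w$, and test (c) at time $s$ with $z-g(t)+g(s)$. Together with \eqref{upper} this gives
\begin{align*}
\Es(t)&\le\|\nabla z\|^2+\hn(\Gamma(s)\cup S_z)+2\Delta\|\nabla w\|+2\Delta(a^{1/2}+2\Delta)+2\Delta^2\\
&\le\|\nabla z\|^2+\hn(\Gamma(s)\cup S_z)+\|\nabla w\|^2+\varepsilon,
\qquad\varepsilon:=7\Delta^2+2\Delta a^{1/2}.
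\end{align*}
By \eqref{stab}, $\|\nabla z\|^2\le\|\nabla u(t)\|^2+2\|\nabla w\|^2+\hn(S_w\sm\Gamma(t))$. Moreover
$$
\hn(\Gamma(s)\cup S_z)\le\hn(\Gamma(t))-\hn(\Sigma\sm S_z)+\hn(S_w\sm\Gamma(t)).
$$
We obtain \eqref{almostmin} for the step from $s$ to $t$, with error $\varepsilon$. By minimality, we
may take $\varepsilon=0$ for $i=1$ and for a step between consecutive nodes.

Finally, divide $[0,\bar t]$ into $\lfloor n/2\rfloor-1$ intervals with the same $\Delta$. In the
incremental case replace each division point by the nodes enclosing it. Repeat $\bar t$ so as to
have $n$ times. Each step has either no error or $\Delta\le C/n$, and we conclude by the
Cauchy-Schwarz inequality.
\end{proof}

We now describe what is seen in a small cube after rescaling. A {\it configuration with $n$ steps}
consists of an open set $O$, rectifiable sets
$\emptyset=\Gamma_0\subseteq\Gamma_1\subseteq\dots\subseteq\Gamma_n\subseteq Q_{10}\cap\overline O$
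of finite measure, functions $u_i$ of class $GSBV^2$ near $\overline{Q_{10}}$, functions $g_i$, and
numbers $d_i\ge0$. One of the following two cases is required to occur.
\begin{itemize}
\item[-] {\it Interior case:} $\overline{Q_{10}}\subseteq O$ and $g_i=0$.
\item[-] {\it Boundary case:} in $Q_{20}$, the set $O$ coincides with a rotated epigraph of a $C^2$
function with first and second derivatives bounded by $1$. Moreover $|Q_7\sm O|\ge|Q_7|/4$ and
$\sum_{i=1}^n\|g_i-g_{i-1}\|_{C^2(\overline{Q_{10}})}\le1$, where $g_0:=0$.
\end{itemize}
We set $U:=O\cap Q_{10}$ and $\Sigma_i:=\Gamma_i\sm\Gamma_{i-1}$, and we let $\Ws$ be the space of all
$w\in GSBV^2(\R^N)$ vanishing a.e. outside $U$. We require that $u_i=g_i$ a.e. in $Q_{10}\sm O$, that
$S_{u_i}\cap Q_{10}\subseteq\Gamma_i$, and that for all $w\in\Ws$
\begin{gather}
2\int\nabla u_i\cdot\nabla w\le\int|\nabla w|^2+\hn(S_w\sm\Gamma_i),\label{S}\\
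\hn(\Sigma_i\sm S_{u_i-w})\le3\int|\nabla w|^2+2\hn(S_w\sm\Gamma_i)+d_i.\label{M}
\end{gather}

\begin{theorem}\label{key}
For all $D,q\ge1$ there is $m_0=m_0(N,D,q)>0$ such that no configuration satisfies
\begin{equation}\label{hyp}
0<m:=h(\Gamma_n\cap Q_1)\le m_0,\qquad h(\Gamma_n)\le Dm,\qquad n\le m^{-q},\qquad\sum_id_i\le m^2.
\end{equation}
\end{theorem}

The proof occupies Sections \ref{tree}--\ref{proofkey}. Let us first derive the main results.

Consider the steps given by Lemma \ref{steps}, and a cube $Q$ with $\overline Q\subseteq\Om'$. Let
$d_i(Q)\ge0$ be the supremum of
$$
\hn(Q\cap\Sigma_i\sm S_{u_i-w})-3\|\nabla w\|^2-2\hn(S_w\sm\Gamma_i)
$$
over all $w\in AD(0)$ vanishing outside $Q$, and let ${\rm Def}_n(Q):=\sum_id_i(Q)$. Competitors
supported in different cubes can be added in \eqref{almostmin}. Hence, for cubes $Q^k$ with disjoint
closures,
\begin{equation}\label{superadd}
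\sum_k{\rm Def}_n(Q^k)\le Cn^{-1/2}.
\end{equation}
If $\overline{Q(x,10\rho)}\subseteq\Om$, the functions $\rho^{-1/2}u_i(x+\rho\,\cdot)$ and the rescaled
cracks, restricted to $Q_{10}$, form an interior configuration. Under \eqref{smooth}, for
$x\in\partial_D\Om$ and $\rho$ small (locally uniformly in $x$) we obtain a boundary configuration in
the same way, after subtracting the constant $g(t_i)(x)$ from $u_i$ and $g(t_i)$. Indeed the rescaled
data have variation $O(\rho^{1/2})$ in $C^2$. In both cases, setting
$\phi(x,r):=h(\Gamma(\bar t)\cap Q(x,r))$, we have
$$
m=\rho^{1-N}\phi(x,\rho),\qquad h(\Gamma_n)=\rho^{1-N}\phi(x,10\rho),\qquad
\sum_id_i=\rho^{1-N}{\rm Def}_n(Q(x,10\rho)).
$$

\begin{proof}[Proof of Theorem \ref{density}]
Let $\gamma:=N-1+\alpha/2$, and let $H'$ be a compact neighborhood of $H$ in $\Om_*$. We claim that
$\phi(y,r)>r^\gamma$ for all $y\in H'\cap\Gamma(\bar t)$ satisfying \eqref{posdens}, provided $r$ is
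small in terms of the data. Such points are dense in $K(\bar t)$ near $H$. So the claim gives
$\phi(x,2r)>r^\gamma$ for $x\in K(\bar t)\cap H$, and the theorem follows.

Suppose that $\phi(y,r)\le r^\gamma$. By \eqref{posdens} there is a largest $s$ of the form
$120^{-k}r$, $k\ge1$, with $\phi(y,s)>s^\gamma$. Then $\phi(y,120s)\le(120s)^\gamma$. If
$\overline{Q(y,10s)}\subseteq\Om$ let $(x,\rho):=(y,s)$. Otherwise choose
$x\in\partial_D\Om\cap\overline{Q(y,10s)}$ and $\rho:=11s$. In both cases
$$
Q(y,s)\subseteq Q(x,\rho)\subseteq Q(x,10\rho)\subseteq Q(y,120s).
$$
Thus $m$ is comparable to $s^{\alpha/2}$, and the second condition in \eqref{hyp} holds with
$D=120^N$. Take $q:=5+4N/\alpha$ and $n:=\lfloor m^{-q}\rfloor$. By \eqref{superadd},
$\sum_id_i\le Cs^{1-N}m^{q/2}\le m^2$ if $r$ is small. This contradicts Theorem \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E_n$ be the set of all $x$ such that ${\rm Def}_n(Q(x,10\rho))>n^{-1/4}\rho^{N-1}$ for some
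$\rho\le1$ with $\overline{Q(x,10\rho)}\subseteq\Om'$. By Vitali's covering lemma and \eqref{superadd},
$h(E_n)\le Cn^{-1/4}$. Hence $\hn$-a.e. $x$ belongs to only finitely many of the sets $E_{2^k}$.
Moreover $\rho^{1-N}\phi(x,\rho)\to0$ for $\hn$-a.e. $x\notin\Gamma(\bar t)$, by
\cite[Theorem 2.56]{AFP}.

Suppose that a point $x\in K(\bar t)$ has both properties. By Theorem \ref{density},
$\phi(x,\rho)\ge\rho^N$ for small $\rho$. So there are arbitrarily small $\rho$ with
$\phi(x,10\rho)\le10^{N+1}\phi(x,\rho)$, and along these radii $m\to0$. Choose
$n=2^k\in[m^{-8},2m^{-8}]$. Then $x\notin E_n$ for small $\rho$, so that
$\sum_id_i\le n^{-1/4}\le m^2$. This contradicts Theorem \ref{key} with $q=9$. We conclude that
$\hn(K(\bar t)\sm\Gamma(\bar t))=0$.

Since $u(t)$ has no jumps in $\Om_*\sm K(t)$, it is locally of class $H^1$ there and attains the
boundary datum, and it is harmonic by \eqref{stab}. Under \eqref{smooth}, $K(t)$ and $\Gamma(t)$ differ
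by a null set. If $(v,K)$ is a competitor with $\hn(K)<\infty$, then the extension of $v$ by $g(t)$
belongs to $AD(g(t))$ and jumps only on $K$, by \cite[Proposition 4.4]{AFP} applied to its
truncations. So the last assertion follows from (c).
\end{proof}

\section{Accessible parts of the crack}\label{tree}

From here to the end of Section \ref{proofkey} we consider a configuration satisfying \eqref{hyp}
with $m$ small, and we write $\Gamma:=\Gamma_n$. We may assume that $D$ is larger than any given
dimensional constant. Let $\beta:=1/(200N^4)$, let $B$ be a power of $4$ in
$[m^{-\beta},4m^{-\beta}]$, and set
$$
A:=B^{2N+8},\qquad L:=\lceil\log^2m\rceil,\qquad r_j:=B^{-j}\quad(0\le j\le J).
$$
The integer $J$ depends only on $N$ and $q$, and is fixed in Proposition \ref{iteration}. Note that
\begin{equation}\label{small}
A^{13N^2}\le m^{-1/N}.
\end{equation}
We write $a\lesssim b$ for $a\le Cb$, and $a\lessapprox b$ for $a\le L^Cb$, where $C$ depends only on
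$N,D,q,J$. A quantity is {\it negligible} if it is $O(m^k)$ for every $k$, as is $2^{-L}$. All the
scales, amplitudes and numbers of terms below are bounded by fixed powers of $m$ and $1/m$, so they do
not affect this property.

We first select in each cube a set on which Poincar\'e's inequality holds in spite of the crack.
Given an open cube $Q$ of side $l$, let $h_Q:=h(\Gamma\cap Q)$. Cover $\Gamma\cap Q$, up to a null set,
by cubes with centers $x_k$ and sides $l_k$ such that $\sum_kl_k^{N-1}\le2h_Q$. For a small
dimensional constant $c_N$, set
$$
\Xi_Q(x):=\sum_k\min\Big\{1,\frac{l_k^{N-1}}{|x-x_k|^{N-1}}\Big\},\qquad
X(Q):=\{x\in Q:\Xi_Q(x)\le c_N\}.
$$
The directions of the lines through $x$ which meet the covering form a set of measure at most
$C\,\Xi_Q(x)$.

\begin{lemma}\label{visible}
The following hold with dimensional constants.
\begin{itemize}
\item[(a)] $|Q\sm X(Q)|\lesssim\int_Q\Xi_Q^{1+1/N}\lesssim l^{1/N}h_Q^{1+1/N}\le l\,h_Q$.
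\item[(b)] Let $v\in GSBV^2(Q)$ with $S_v\subseteq\Gamma$, and let
$I(x):=\int_Q|\nabla v(y)||x-y|^{1-N}dy$. Then $|v(x)-v(x')|\lesssim I(x)+I(x')$ for a.e.
$x,x'\in X(Q)$. In particular
$$
\|v-(v)_{X(Q)}\|_{L^p(X(Q))}\lesssim l\,\|\nabla v\|_{L^p(Q)},\qquad p=1,2.
$$
\item[(c)] If $P$ ranges over disjoint congruent cubes contained in $Q$ and meeting $X(Q)$, then
$\sum_Ph_P\lesssim h_Q$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\int_Q|x-x_k|^{(1-N)(1+1/N)}dx\lesssim l^{1/N}$, so (a) follows from the inequalities of
Minkowski and Chebyshev.

If $c_N$ is small and $x,x'\in X(Q)$, then for at least half of the points $y\in Q$ both segments
$[x,y]$ and $[x',y]$ avoid the covering. By slicing, $v$ is absolutely continuous on almost every such
segment. Integrating $|\nabla v|$ along the segments and averaging in $y$ gives the pointwise bound in
(b). The integral bound follows from Young's inequality for convolutions.

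Finally, if $c_N$ is small, a cube $P$ meeting $X(Q)$ can only meet cubes of the covering which are
smaller than $P$. Each of these meets a bounded number of cubes $P$, and (c) follows.
\end{proof}

For a point $x\in r_j\Z^N$, considered at level $j$, let $\mu(x):=h(\Gamma\cap Q(x,r_j))$. We call $x$
{\it light} if $\mu(x)\le\varepsilon_Nr_j^{N-1}$. Here $\varepsilon_N$ is so small that $X(Q(x,r_j))$
then fills at least $9/10$ of $Q(x,r_j)$.

\begin{lemma}\label{treelem}
There is a finite tree with levels $0,\dots,J$ and root $0$, whose nodes of level $j$ are labelled by
points $x\in r_j\Z^N$, with the following properties. Each node has a light companion
$x^\circ\in r_j\Z^N$ with $|x^\circ-x|\le r_j$, and $x^\circ=x$ if $x$ is light. Setting
$X_x:=X(Q(x^\circ,r_j))$, we have:
\begin{itemize}
\item[(a)] $h(\Gamma\cap Q(x,10r_j))\le D\mu(x)$;
\item[(b)] for $j<J$ the children $y$ of $x$ are distinct points of $Q(x,3r_j)$, and
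$\mu(x)\lesssim\sum_y\mu(y)\lesssim\mu(x)$;
\item[(c)] for every child $y$ of $x$ and every $v\in\Ws$ with $S_v\subseteq\Gamma$,
$$
|(v)_{X_y}-(v)_{X_x}|\lesssim B^{N-1}r_j^{1-N/2}\|\nabla v\|_{L^2(Q(x,4r_j))}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
The root is light and satisfies (a) by \eqref{hyp}. Let $x$ be a node with $\mu(x)>0$, let $r:=r_j$ and
$s:=r/B$, and consider the nearest neighbor graph on $s\Z^N\cap Q(x,3r)$.

We call a vertex $y$ a {\it seed} if it is light, $Q(y,s)\subseteq Q(x^\circ,r)$, and $X_x$ fills at
least half of $Q(y,s)$. At least $cB^N$ vertices have the last two properties. By Lemma
\ref{visible}(c), at most $CB^{N-1}$ of these are not light. So the number of seeds is $\gtrsim B^N$.
Let $\As$ be the set of vertices joined to a seed by a path of light vertices. Let $\As'$ be the set of
vertices outside $\As$ having a neighbor in $\As$; they are not light. The companion of $y\in\As'$ is
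such a neighbor.

Every $y\in\As\cup\As'$ satisfies (c). Indeed, join $y^\circ$ to a seed by a simple path in $\As$,
which has at most $CB^N$ vertices. The sets $X(Q(\cdot,s))$ of consecutive vertices overlap in measure
$\gtrsim s^N$, and the same is true of $X_x$ and the set of the seed. By Lemma \ref{visible}(b) and the
Cauchy-Schwarz inequality, the difference of the means is at most
$C(B^{N/2}s^{1-N/2}+s^{-N/2}r)\|\nabla v\|_{L^2(Q(x,4r))}$, which gives (c).

Let $\nu(t)$ be the sum of $\mu(y)$ over $y\in(\As\cup\As')\cap Q(x,t)$. We claim that
\begin{equation}\label{nu}
\mu(x)\lesssim\nu(2r+s),\qquad\nu(3r)\lesssim B\mu(x).
\end{equation}
Let $E$ be the union of the cubes $\overline{Q(y,s/2)}$ over the vertices $y\notin\As$. Because of the
seeds, Lemma \ref{boxing} applies in $Q(x,2r)$, where the perimeter of $E$ is $\lesssim\nu(2r+s)$. The
part of $Q(x,r)$ outside $E^{(1)}$ is covered by the cubes $Q(y,s)$ with $y\in\As\cap Q(x,2r)$. This
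proves the first inequality. For the second one we use (a): a cube of side $l\lesssim r$ in a covering
of $\Gamma\cap Q(x,10r)$ contributes at most $Cl^{N-1}(1+l/s)$ to $\nu(3r)$.

Since $B$ is large, \eqref{nu} yields $t\in[2r+s,3r-11s]$ with $\nu(t+11s)\le2\nu(t)$. Call
$y\in(\As\cup\As')\cap Q(x,t)$ {\it eligible} if it satisfies (a) at level $j+1$. The vertices in
$\As'\cap Q(x,t)$ are eligible, as $D\ge20^{N-1}/\varepsilon_N$. Let $y\in\As\cap Q(x,t)$ be not
eligible, and consider the vertices $y'$ in $\overline{Q(y,10s)}$. Either one of them lies in $\As'$,
and then $\mu(y)\le\mu(y')$, or all of them lie in $\As$, and then $D\mu(y)\le\sum_{y'}\mu(y')$. Hence
$$
\nu(t)\le\sum_{y\ {\rm eligible}}\mu(y)+C_N\sum_{y\in\As'}\mu(y)+\frac{C_N}{D}\,\nu(t+11s).
$$
For $D\ge4C_N$ the last term can be absorbed. All vertices of $\As'$ satisfy (a), so the vertices of
$\As\cup\As'$ satisfying (a) have total weight $\gtrsim\mu(x)$. Each of them has weight at most
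$D\mu(x)$. We can therefore choose among them a family of children, with positive weights, for which
(b) holds.
\end{proof}

By induction on the level, the cubes $Q(x,10r_j)$ of level $j$ have bounded overlap, and the total
weight of each level is comparable to $m$. The {\it leaves}, that is the nodes of level $J$, which
descend from a node $x$ of level $j$ lie in $Q(x,4r_j)$ and have total weight
$\lesssim\mu(x)\lesssim r_j^{N-1}$. We record a consequence. Let $\lambda$ be a finite measure and
$\vartheta>0$. Then the leaves having an ancestor $x$ (possibly the leaf itself), of some level $j$, with
\begin{equation}\label{hot}
\lambda(Q(x,4r_j))>\vartheta r_j^{N-1}
\quad\mbox{have total weight}\quad\lesssim\lambda(\R^N)/\vartheta.
\end{equation}

For a leaf $x$ let $Y_x:=Q(x,r_J)$ if $x$ is light, and $Y_x:=Q(x,2r_J)$ otherwise. In both cases
$Q(x^\circ,r_J)\subseteq Y_x$ and $|Y_x\sm X_x|\lesssim r_J\mu(x)$. Let $Y:=\bigcup_xY_x$. For a set $E$
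of finite perimeter we define
$$
[E]:=\sum_{x\ {\rm leaf}}\min\Big\{\mu(x),\ \mu(x)\frac{|E\cap X_x|}{|X_x|}
+\hn(Y_x\cap\partial^*E\sm\Gamma)\Big\}.
$$
Clearly $[E\cup E']\le[E]+[E']$. The next lemma shows that a set with small $[E]$ cannot hide the crack.

\begin{lemma}\label{hide}
{\rm (a)} For every set $E$ of finite perimeter, $m\lesssim[E]+\hn(\Gamma\cap Y\sm E^{(1)})$.

{\rm (b)} Let $v\in\Ws$ be nonnegative with $S_v\subseteq\Gamma$, let $\delta>0$, and let $m'$ be the
total weight of the leaves with $(v)_{X_x}>\delta/B$. Then there is $t\in\,]\delta,2\delta[$ such that
$\{v>t\}$ has finite perimeter and
$$
[\{v>t\}]\lesssim m'+\frac mB+\frac{Br_J}{\delta^2}\int|\nabla v|^2.
$$
\end{lemma}

\begin{proof}
(a) If $|E\cap X_x|\ge|X_x|/2$, the leaf $x$ contributes at least $\mu(x)/2$ to $[E]$. Otherwise, since
$\partial^*E$ and $E^{(1)}$ are disjoint, Lemma \ref{boxing} in $Y_x$ gives
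$$
\mu(x)\lesssim\hn(\Gamma\cap Y_x\sm E^{(1)})+\hn(Y_x\cap\partial^*E\sm\Gamma).
$$
We conclude by summing over the leaves.

(b) Let $x$ be a leaf with $(v)_{X_x}\le\delta/B$. Then $\{v>\delta\}$ fills at most a fraction $1/B$ of
$X_x$, and by Lemma \ref{visible}(b)
$$
|Y_x\cap\{v>\delta\}|\lesssim r_J\mu(x)+r_J^2\delta^{-2}\int_{Y_x}|\nabla v|^2.
$$
Set $p:=r_J\delta^{-2}\int|\nabla v|^2$. By \eqref{coarea} and the Cauchy-Schwarz inequality, the sum of
$\hn(Y_x\cap\partial^*\{v>t\}\sm\Gamma)$ over these leaves has mean value
$\lesssim(pm)^{1/2}+p\lesssim m/B+Bp$ on $]\delta,2\delta[$.
\end{proof}

\section{Linear problems on increasing cracks}\label{linear}

For $0\le i\le n$ let $V_i:=\{w\in\Ws\cap L^2:S_w\subseteq\Gamma_i\}$. Given a bounded measurable
function $\kappa\ge1$, these are increasing Hilbert spaces for
$$
\langle v,w\rangle_\kappa:=\int(\nabla v\cdot\nabla w+\kappa vw)\,dx.
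$$
For $f\in L^2(U)$ let $G_i^\kappa f\in V_i$ be defined by $\langle G_i^\kappa f,w\rangle_\kappa=\int fw$
for all $w\in V_i$. It is the projection of $G_n^\kappa f$ on $V_i$, so the increments
$(G^\kappa_i-G^\kappa_{i-1})f$ are orthogonal. We use the index $R$ when $\kappa=R^{-2}$, and we write
$\|\cdot\|$ for the norm with $\kappa=1$. The letter $R$ always denotes a power of $2$ in $[r_J,1/L]$.

Points (c) and (d) below are the classical arguments of Agmon \cite{Ag} and Stampacchia \cite{St}.

\begin{lemma}\label{basic}
Let $\kappa\ge R^{-2}$.
\begin{itemize}
\item[(a)] $G_i^\kappa$ preserves positivity, and $|f|\le a\kappa$ implies $|G_i^\kappa f|\le a$.
\item[(b)] If $F\ge0$ and $M:=\max_{1\le i\le n}G_i^\kappa F$, then $M\in V_n$ and
$\|M\|_\kappa^2\lessapprox R^2\int_UF^2$.
\item[(c)] If $z=G_i^Rf$, the integral of $|\nabla z|^2+R^{-2}z^2$ outside the $LR$-neighborhood of
the support of $f$ is $\lesssim e^{-L}R^2\int_Uf^2$.
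\item[(d)] If $z\in V_i$ is bounded and $|\langle z,w\rangle_R|\le\lambda\int(|\nabla w|+|w|)$ for all
bounded $w\in V_i$, then $\|(|z|-4\lambda RL)^+\|_R\lesssim2^{-L}\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), test with truncations of the solution. For (b), apply \eqref{RM} to the increments of
$(\nabla G_i^\kappa F,\sqrt\kappa\,G_i^\kappa F)$, and use $|\nabla M|\le\max_i|\nabla G_i^\kappa F|$.
For (c), test with $e^{2\varphi}z$, where $\varphi$ is the distance from the support of $f$ divided by
$2R$. This gives $\frac34\|e^\varphi z\|_R^2\le\int fz\le R^2\int_Uf^2$. For (d), testing with
$(z-t)^+$, $t\ge0$, gives $\|(z-t)^+\|_R\le2\lambda|\{z>t\}|^{1/2}$. Hence
$|\{z>t+4\lambda R\}|\le\frac14|\{z>t\}|$. We iterate $L$ times, and we argue likewise for $-z$.
\end{proof}

Let $k=k(R)<J$ be the last level with $r_k\ge LR$. We set
$$
Z_R:=\bigcup_{x\ {\rm of\ level}\ k}Q(x,7r_k),\qquad
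\sigma_R:=\begin{cases}m^{1+1/N}&\mbox{if }k=0,\\ r_km&\mbox{if }k\ge1.\end{cases}
$$
Note that $\sigma_R\le BLRm$. The energy released by the whole crack under a fixed load can be estimated
in terms of $\sigma_R$.

\begin{lemma}\label{release}
{\rm (a)} If $|f|\le b1_{Z_R}$, then $\|(G_n^R-G_0^R)f\|_R^2\lesssim Bb^2R^2\sigma_R$.

{\rm (b)} If $\varphi\in C^2_c(Z_R)$ and $w\in V_n$, then
$|\int(\nabla\varphi\cdot\nabla w+w\Delta\varphi)|\lesssim\sigma_R^{1/2}\|\varphi\|_{C^2}\|w\|_R$.
\end{lemma}

\begin{proof}
Let $\Xi:=\min\{1,\sum_Q\Xi_Q1_Q\}$, where $Q$ ranges over the cubes $Q(x,10r_k)$ of level $k$. By
Lemmas \ref{visible}(a) and \ref{treelem}, $\int\Xi^2\lesssim\sigma_R$. Let $\varphi\in W^{2,p}(\R^N)$,
$p>N$, vanish in $U$ outside the cubes $Q(x,9r_k)$. For a unit vector $\xi$ set
$$
\eta_\xi(y):=\min\big\{1,\ R^{-1}\inf\{|t|:y+t\xi\in\Gamma\}\big\}.
$$
For $w\in V_n$, the function $\eta_\xi w$ is absolutely continuous on almost every line parallel to
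$\xi$. So $\int\partial_\xi(\eta_\xi w\,\partial_\xi\varphi)=0$, and therefore
$$
\Big|\int(\partial_\xi\varphi\,\partial_\xi w+w\,\partial^2_\xi\varphi)\Big|
\le\int_{\{\eta_\xi<1\}}\big(|\nabla\varphi|+R|\nabla^2\varphi|\big)\big(|\nabla w|+R^{-1}|w|\big).
$$
For a.e. $y\in Q(x,9r_k)$, the directions with $\eta_\xi(y)<1$ have measure $\lesssim\Xi(y)$. Averaging
in $\xi$ we obtain
\begin{equation}\label{parts}
\Big|\int(\nabla\varphi\cdot\nabla w+w\Delta\varphi)\Big|
\lesssim\big\|\Xi\,(|\nabla\varphi|+R|\nabla^2\varphi|)\big\|_{L^2(U)}\|w\|_R.
\end{equation}
This proves (b).

For (a), let $v:=G_0^Rf$. Then $|v|\le bR^2$, $|\Delta v|\le2b$ in $U$, and $v=0$ on
$\partial O\cap Q_{10}$. The interior and boundary $W^{2,p}$ estimates \cite[Chapter 9]{GT}, applied on
balls of radius $R$, show that $|\nabla v|+R|\nabla^2v|$ has norm at most $C_pbR$ in $L^p(O\cap Q_9)$.
Let $\chi$ be a smooth cut-off function, equal to $1$ on the cubes $Q(x,8r_k)$ and supported in the
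cubes $Q(x,9r_k)$, with $r_k|\nabla\chi|+r_k^2|\nabla^2\chi|\lesssim1$. Let $\varphi$ be a $W^{2,p}$
extension of the restriction of $\chi v$ to $O$. By Lemma \ref{basic}(c), up to negligible multiples of
$b\|w\|_R$,
$$
\langle G_n^Rf-v,w\rangle_R=\int fw-\langle v,w\rangle_R
\quad\mbox{equals}\quad-\int(\nabla\varphi\cdot\nabla w+w\Delta\varphi).
$$
By \eqref{parts} and H\"older's inequality, $\|G_n^Rf-v\|_R^2\le C_pb^2R^2\sigma_R^{1-2/p}$. It remains
to choose $p$, depending on $N$ and $J$, so large that $\sigma_R^{-2/p}\le B$.
\end{proof}

We now let the load depend on the step. For a family $z=(z_i)_{1\le i\le n}$ in $GSBV^2(\R^N)$, we define
the {\it cost} of removing its new jumps by
$$
\Cs(z):=\inf\Big\{\sum_i\|w_i\|^2+[E]\ :\ w_i\in V_i,\quad
\Sigma_i\cap Y\cap S_{z_i-w_i}\subseteq E^{(1)}\mbox{ for all }i\Big\},
$$
where $E$ ranges over the sets of finite perimeter. We have $\Cs(z+z')\le2\Cs(z)+2\Cs(z')$, and
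$\Cs(z)\le\sum_i\|z_i\|^2$ if $z_i\in V_i$. For $f=(f_i)$ we write $G^Rf:=(G_i^Rf_i)$.

If the $f_i$ are bounded by a power of $1/m$ and vanish on $Z_R$, then $\Cs(G^Rf)$ is negligible. To see
this, take $w_i:=\chi G_i^Rf_i$, where $\chi$ is a cut-off function equal to $1$ on
$\bigcup Q(x,5r_k)\supseteq Y$ and to $0$ outside $\bigcup Q(x,6r_k)$, and use Lemma \ref{basic}(c).
Thus bounded loads may always be restricted to $Z_R$.

Let $X^\rho$ be the union of the sets $X_x$ and $X(Q(x,7r_j))$ over all nodes of all levels $j$ with
$r_j\ge\rho$. For $0<\omega\le1/m$ and $s\ge r_J$, we consider the supremum of $\Cs(G^Rf)$ over $R\ge s$
and over three classes of loads:
\begin{itemize}
\item[-] $\fa(\omega,s)$: $|f_i|\le F$ for a single function $F$ with $R^2\int_UF^2\le\omega m$;
\item[-] $\fb(\omega,s)$: $|f_i|\le\omega^{1/2}R^{-3/2}$;
\item[-] $\fc(\omega,s)$: $|f_i|\le\omega^{1/2}R^{-3/2}1_{X^\rho}$, with $\rho=A^{-8}R$.
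\end{itemize}
These quantities increase with $\omega$ and decrease with $s$. For a load of the second class we have
$|Z_R\sm X^\rho|\lesssim\sigma_R$ by Lemma \ref{visible}(a). Splitting the load accordingly, we get
\begin{equation}\label{bineq}
\fb(\omega,s)\lesssim\fc(\omega,s)+\fa(B^2\omega,s)+m^2\qquad(\omega\le1).
\end{equation}
The next lemma treats loads on the thick part $X^\rho$.

\begin{lemma}\label{thick}
Let $\ell\in[m,1/B]$ be a power of $4$ with $R':=\ell^{1/2}R\ge r_J$. If
$|f_i|\le\omega^{1/2}R^{-3/2}1_{X^{\ell R}}$, then
$$
\Cs(G^Rf)\lessapprox\ell^{-N}B\omega\,\frac{\sigma_R}R+\fa(C\ell\omega,R')+\fb(\ell\omega,R')+m^2.
$$
\end{lemma}

\begin{proof}
Let $b:=\omega^{1/2}R^{-3/2}$ and $\rho:=\ell R$. We may assume that $f_i=0$ outside $Z_R$. Let $P$ range
over the open dyadic cubes of side $\rho$ which lie in $Z_R$ and meet $X^\rho$. By Lemmas \ref{visible}
and \ref{treelem}, $\sum_P|P\sm X(P)|\lesssim\rho\sum_Ph_P\lesssim\rho m$. With
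$c_{i,P}:=(f_i)_{X(P)}$, or $c_{i,P}:=0$ if $|X(P)|=0$, we split $f_i$ into
$$
f_i^1:=\sum_Pf_i1_{P\sm X(P)},\qquad f_i^2:=\sum_Pc_{i,P}1_{X(P)},\qquad
f_i^3:=\sum_P(f_i-c_{i,P})1_{X(P)}.
$$
Since $R^2b^2\rho m=\ell\omega m$, we have $\Cs(G^Rf^1)\le\fa(C\ell\omega,R')$.

For $f^2$ we take $w_i:=\sum_Pc_{i,P}v_{i,P}$, where $v_{i,P}:=(G_i^R-G_{i-1}^R)1_{X(P)}$. Then
$G_i^Rf_i^2-w_i\in V_{i-1}$ does not jump on $\Sigma_i$. By Lemma \ref{basic}(c), $v_{i,P}$ has negligible
energy outside the $LR$-neighborhood of $P$, and these neighborhoods have overlap
$\lesssim(L/\ell)^N$. By orthogonality in $i$,
$$
\sum_i\|w_i\|_R^2\lessapprox\ell^{-N}b^2\sum_{i,P}\|v_{i,P}\|_R^2+m^2
=\ell^{-N}b^2\sum_P\|(G_n^R-G_0^R)1_{X(P)}\|_R^2+m^2.
$$
The last sum is the average of $\|(G_n^R-G_0^R)\sum_P\pm1_{X(P)}\|_R^2$ over all choices of signs. By
Lemma \ref{release}(a) it is $\lesssim BR^2\sigma_R$. This gives the first term of the statement.

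Finally let $z_i:=G_i^Rf_i^3$. By Lemma \ref{visible}(b), $|\int f_i^3w|\lesssim b\rho\int|\nabla w|$ for
$w\in V_i$. By Lemma \ref{basic}(d), $z_i$ is the sum of a function bounded by $CLb\rho R=CLb(R')^2$ and
of a function with negligible $L^2$ norm. Now
$$
z_i=G_i^{R'}\big(f_i^3+((R')^{-2}-R^{-2})z_i\big).
$$
Up to a negligible term this load is bounded by $CLb$, and
$(CLb)^2(R')^3=C^2L^2\ell^{3/2}\omega\le\ell\omega$. Hence $\Cs(z)\lesssim\fb(\ell\omega,R')+m^2$.
\end{proof}

We come to the central estimate. It concerns loads with an arbitrary majorant, which may be concentrated
in thin channels.

\begin{lemma}\label{thin}
Let $\omega\le1$ and $s':=m^{2q+3}s^2\ge r_J$. Then
$$
\fa(\omega,s)\lessapprox\frac mB+\omega m+\fc(A^4\omega,s')+\fb(B^{-6}\omega,s').
$$
\end{lemma}

\begin{proof}
Let $R\ge s$, $|f_i|\le F$ and $R^2\int_UF^2\le\omega m$. Let $j_0$ be the first level with $r_{j_0}\le R$,
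and $j_1$ the first level with $r_{j_1}\le m^{2q+2}R^2$. Then $r_{j_1}\ge s'$. For $j_0\le j\le j_1$ we
define recursively, starting from $\kappa_{j_0}:=R^{-2}$,
$$
a_j:=B^{N+1}(\omega r_j)^{1/2},\qquad M^j:=\max_iG_i^{\kappa_j}F,\qquad v_i^j:=G_i^{\kappa_j}f_i,
$$
and, for $j<j_1$,
$$
\kappa_{j+1}:=\kappa_j+r_{j+1}^{-2}1_{W_{j+1}},\qquad
W_{j+1}:=\{M^j\le a_j\}\cap\bigcup_{x\ {\rm of\ level}\ j+1}X_x.
$$
By positivity, $|v_i^j|\le M^j$. We have $G^Rf=\sum_{j_0\le j<j_1}(v^j-v^{j+1})+v^{j_1}$, a sum of at most
$J+1$ terms.

\smallskip
{\it Step 1: the differences.}
The function $z_i:=v_i^j-v_i^{j+1}$ equals $G_i^{\kappa_{j+1}}(r_{j+1}^{-2}1_{W_{j+1}}v_i^j)$. By Lemma
\ref{basic}(a) and the definition of $W_{j+1}$, we have $|z_i|\le a_j$ everywhere. With
$R_j:=\min\{R,Ar_j\}$ we rewrite its equation as $z_i=G_i^{R_j}(f_i'+f_i'')$, where
$$
f_i':=r_{j+1}^{-2}1_{W_{j+1}}v_i^j-(\kappa_{j+1}-R^{-2})z_i,\qquad f_i'':=(R_j^{-2}-R^{-2})z_i.
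$$
The load $f_i'$ vanishes outside $X^{r_{j+1}}\subseteq X^{A^{-8}R_j}$, and
$$
|f_i'|^2R_j^3\lesssim a_j^2r_{j+1}^{-4}(Ar_j)^3=B^{-2}A^4\omega.
$$
The load $f_i''$ is zero unless $R_j=Ar_j$, in which case $|f_i''|^2R_j^3\le a_j^2/(Ar_j)=B^{-6}\omega$.
Hence $\Cs(z)\lesssim\fc(A^4\omega,s')+\fb(B^{-6}\omega,s')$.

\smallskip
{\it Step 2: the last majorant is small on most leaves.}
By Lemma \ref{basic}(b), the measure $\lambda$ with density $\sum_j(|\nabla M^j|^2+\kappa_j(M^j)^2)$ has
mass $\lessapprox\omega m$. By \eqref{hot}, except for leaves of total weight $\lessapprox m/B$, the
ancestors $x_0,\dots,x_J$ of a leaf $x_J$ satisfy
\begin{equation}\label{cool}
\lambda(Q(x_l,4r_l))\le B\omega r_l^{N-1}\qquad\mbox{for all }l.
\end{equation}
For such a leaf we claim that
\begin{equation}\label{means}
(M^j)_{X_{x_l}}\le a_j/B\qquad\mbox{for }j_0\le j\le j_1,\quad j\le l\le J.
\end{equation}
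We argue by induction on $j$. First, $\kappa_j\ge(Br_j)^{-2}$ on at least half of $X_{x_j}$. This is clear
for $j=j_0$. For $j>j_0$ it follows from \eqref{means} for $j-1$, with $l=j$, and Chebyshev's inequality.
By \eqref{cool}, the mean of $M^j$ on this part of $X_{x_j}$ is $\lesssim B^{3/2}(\omega r_j)^{1/2}$. By
Lemma \ref{visible}(b), Lemma \ref{treelem}(c) and \eqref{cool}, we deduce
$(M^j)_{X_{x_l}}\lesssim B^{N-1/2}(\omega r_j)^{1/2}$ for all $l\ge j$. This proves \eqref{means}.

Lemma \ref{hide}(b) now gives $t\in\,]a_{j_1},2a_{j_1}[$ such that $E:=\{M^{j_1}>t\}$ satisfies
$[E]\lessapprox m/B$.

\smallskip
{\it Step 3: the last term.}
Let $\kappa:=\kappa_{j_1}$ and $v_i:=v_i^{j_1}$. Consider the closed subspaces
$$
V_i':=\{w\in V_i:w=0\mbox{ a.e. outside }E\},\qquad
V_i'':=\{w\in V_i':\hn(S_w\cap\Sigma_i\sm E^{(1)})=0\},
$$
and the corresponding solution operators $G_i'$ and $G_i''$ for $\langle\cdot,\cdot\rangle_\kappa$. We have
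$V_{i-1}'\subseteq V_i''\subseteq V_i'$. The set $E$ and the functions
$$
w_i:=v_i-G_i''f_i=(v_i-G_i'f_i)+(G_i'-G_i'')f_i
$$
are admissible in the definition of $\Cs(v^{j_1})$. We estimate the two parts of $w_i$.

The function $v_i-G_i'f_i$ is orthogonal to $V_i'$ and bounded by $t$ outside $E$. Testing with
truncations, it is bounded by $t$ everywhere. Therefore
$$
\sum_i\|v_i-G_i'f_i\|_\kappa^2=\sum_i\int f_i(v_i-G_i'f_i)\le nt\int_UF
\lesssim m^{-q}B^{N+1}\omega\,\frac{(r_{j_1}m)^{1/2}}R\le\omega m.
$$

Next, a function of $V_i'$ which has an approximate limit at a point outside $E^{(1)}$ has limit zero
there. So $V_i''$ consists exactly of the functions of $V_i'$ with approximate limit zero $\hn$-a.e. on
$\Sigma_i\sm E^{(1)}$. For $f\ge0$ we have $0\le(G_i''f-G_i'f)^+\le G_i''f$, and hence
$(G_i''f-G_i'f)^+\in V_i''$. Testing both equations with this function shows that it vanishes. Thus
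$G_i'-G_i''$ preserves positivity. This allows us to replace all the loads $f_i$ by the single load $F$:
$$
\|(G_i'-G_i'')f_i\|_\kappa^2=\int f_i(G_i'-G_i'')f_i\le\int F(G_i'-G_i'')F\le\int F(G_i'-G_{i-1}')F.
$$
The sum over $i$ telescopes, and it is at most $R^2\int_UF^2\le\omega m$. Hence
$\Cs(v^{j_1})\lessapprox m/B+\omega m$.
\end{proof}

We combine these estimates by setting
$$
\Ts(\omega,s):=\fa(\omega,s)+\fb(B^{-3}\omega,s)+\fc(A^5\omega,s).
$$

\begin{proposition}\label{iteration}
If $J=J(N,q)$ is large enough, then for all $\omega\le1$
$$
\Ts(\omega,m)\lessapprox\frac mB+A^{8N+6}\omega m.
$$
\end{proposition}

\begin{proof}
Use Lemma \ref{thin}, inequality \eqref{bineq}, and Lemma \ref{thick} with $\ell=A^{-8}$. As long as
$s'=m^{2q+3}s^2\ge r_J$, they give
$$
\Ts(\omega,s)\lessapprox\frac mB+A^{8N+6}\omega m+\Ts(\omega/B,s').
$$
We iterate this inequality $\lceil(q+2)/\beta\rceil$ times, starting from $s=m$. The final scale $s_*$ is
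a power of $m$ with exponent depending only on $N$ and $q$, and we fix $J$ so that $r_J\le s_*$. The final
value $\omega_*$ of $\omega$ is at most $m^{q+2}$.

It remains to bound $\Ts(\omega_*,s_*)$. Taking $w_i=G_i^Rf_i$ gives $\fa(\omega,s)\le n\omega m$. Taking
$w_i=(G_i^R-G_0^R)f_i$ for loads supported in $Z_R$, Lemma \ref{release}(a) gives
$\fc(\omega,s)\le\fb(\omega,s)\lessapprox nB^2\omega m+m^2$. Since $n\le m^{-q}$ and $A^6\le1/m$, we get
$\Ts(\omega_*,s_*)\lessapprox m^2$.
\end{proof}

\section{Proof of Theorem \ref{key}}\label{proofkey}

We keep the assumptions and the notation of Sections \ref{tree} and \ref{linear}, and we look for a
contradiction. The functions $u_i$ may be very large in regions almost enclosed by the crack. We will
replace them by bounded solutions $y_i$ of linear problems, remove the new jumps of $y_i$, and return to
$u_i$ in \eqref{M}. Let $R$ be a power of $2$ comparable to $L^{-3}$. Then $k(R)=0$, $Z_R=Q_7$ and
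$\sigma_R=m^{1+1/N}$.

\smallskip
{\it Step 1: consequences of stability.}
Let $E\subseteq Q_{10}$ have finite perimeter. Taking $w=(u_i-g_i)1_E$ in \eqref{S}, we get
\begin{equation}\label{sets}
\int_E|\nabla u_i|^2\le\hn(\partial^*E\sm\Gamma_i)+C|E|.
\end{equation}
By \eqref{coarea} it follows that
\begin{equation}\label{mult}
\int|v||\nabla u_i|^2\lesssim\int(|\nabla v|+|v|)\qquad\mbox{for all }v\in V_i.
\end{equation}
By \eqref{sets}, the energy of $u_i$ in $Q(x,r)\cap Q_7$ is $\lesssim r^{N-1}$. Summing over dyadic annuli,
the potential $I$ of Lemma \ref{visible}(b) is bounded in $Q_7$. So the oscillation of $u_i$ on
$X:=X(Q_7)$ is bounded. In the boundary case $X\sm O$ has positive measure, and $|u_i|\le1$ there. In the
interior case we may subtract a constant from each $u_i$. In both cases we obtain $|u_i|\le C_0$ a.e. on
$X$, with $C_0$ dimensional. Recall also that $|Q_7\sm X|\lesssim m^{1+1/N}$.

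\smallskip
{\it Step 2: a bounded replacement.}
Let $\Lambda:=C_0+12$. Let $\Phi$ be smooth, odd and nondecreasing, with bounded first and second
derivatives, such that $\Phi(s)=s$ for $|s|\le\Lambda$ and $|\Phi|\le\Lambda+1$. Let
$\zeta\in C_c^\infty(Q_7;[0,1])$ be equal to $1$ on $Q_6$. Denote by $\Pi_i$ the orthogonal projection on
$V_i$ for $\langle\cdot,\cdot\rangle_R$, and set
$$
\psi_i:=\zeta\Phi(u_i),\qquad y_i^0:=\zeta g_i-\Pi_i(\zeta g_i),\qquad
y_i:=y_i^0+G_i^R(R^{-2}\psi_i),\qquad e_i:=\psi_i-y_i.
$$
By truncation $|y_i^0|\le1$, so that $|y_i|\le\Lambda+2$. Moreover $e_i\in V_i$, and
$\langle e_i,w\rangle_R=\int\nabla\psi_i\cdot\nabla w$ for $w\in V_i$. By \eqref{S}, $\nabla u_i$ is
orthogonal to the gradients of functions in $V_i$. We apply this to $\zeta\Phi'(u_i)w$, with $w\in V_i$
bounded, and we find
\begin{equation}\label{error}
\langle e_i,w\rangle_R=\int\Phi(u_i)\nabla\zeta\cdot\nabla w
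-\int w\big(\Phi'(u_i)\nabla\zeta\cdot\nabla u_i+\zeta\Phi''(u_i)|\nabla u_i|^2\big).
\end{equation}
By \eqref{mult}, the right hand side is $\lesssim\int(|\nabla w|+|w|)$ in absolute value. Hence
$\|e_i\|_R\lesssim1$ and, by Lemma \ref{basic}(d),
\begin{equation}\label{neg1}
\|(|e_i|-1)^+\|_R\quad\mbox{is negligible.}
\end{equation}

Let $\Theta_i:=\chi\,\theta(u_i)$. Here $\chi\in C_c^\infty(Q_6;[0,1])$ is equal to $1$ on
$Q_5\supseteq Y$, and $\theta\in C_c^\infty(]-\Lambda,\Lambda[;[0,1])$ is equal to $1$ on
$[1-\Lambda,\Lambda-1]$. For $1\le k\le L$, the right hand side of \eqref{error} vanishes when
$w=\Theta_i^{2k}e_i$. With $v:=\Theta_i^{k-1}e_i$, we deduce from \eqref{mult} that
$$
\|\Theta_i^ke_i\|_R^2=\int e_i^2|\nabla\Theta_i^k|^2\lesssim L^2\int v^2(1+|\nabla u_i|^2)
\lesssim L^2\int(v^2+|v||\nabla v|)\lesssim L^2R\,\|\Theta_i^{k-1}e_i\|_R^2.
$$
Since $L^2R$ is small, iteration shows that
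\begin{equation}\label{neg2}
\|\Theta_i^Le_i\|_R\quad\mbox{is negligible.}
\end{equation}

\smallskip
{\it Step 3: the cost of $y$.}
We claim that $\Cs(y)\lessapprox m/B$. We split $y$ into three parts.

The loads $R^{-2}\psi_i1_{Q_7\sm X}$ belong to the first class, with $\omega\lessapprox m^{1/N}$. By
Proposition \ref{iteration} and \eqref{small}, their cost is $\lessapprox m/B$.

To the loads $R^{-2}\psi_i1_X$ we apply Lemma \ref{thick} with $\omega\lessapprox1$ and
$\ell:=A^{-8N-8}$, noting that $R'\ge m$. By Proposition \ref{iteration} and \eqref{small}, their cost is
$$
\lessapprox\ell^{-N}Bm^{1+1/N}+\frac mB+A^{8N+6}B^3\ell m\lesssim\frac mB.
$$

For $y^0$ we take $w_i:=-(\Pi_i-\Pi_{i-1})(\zeta g_i)$, so that $y_i^0-w_i$ does not jump on $\Sigma_i$.
Let $\varphi\in C_c^2(Q_7)$ and $f:=-\Delta\varphi+R^{-2}\varphi$. Then $\Pi_0\varphi=G_0^Rf$, while
$\Pi_n\varphi-G_n^Rf$ is estimated by Lemma \ref{release}(b). Together with Lemma \ref{release}(a) this gives
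$\|(\Pi_n-\Pi_0)\varphi\|_R\lessapprox(B\sigma_R)^{1/2}\|\varphi\|_{C^2}$. Writing
$g_i=\sum_{l\le i}(g_l-g_{l-1})$, we get by Minkowski's inequality and orthogonality
$$
\Big(\sum_i\|w_i\|_R^2\Big)^{1/2}\le\sum_l\|(\Pi_n-\Pi_0)(\zeta(g_l-g_{l-1}))\|_R
\lessapprox(Bm^{1+1/N})^{1/2}.
$$
This proves the claim. Hence there are $w_i\in V_i$ and a set $E_0$ such that
\begin{equation}\label{costy}
\sum_i\|w_i\|^2+[E_0]\lessapprox\frac mB,\qquad\Sigma_i\cap Y\cap S_{y_i-w_i}\subseteq E_0^{(1)}.
\end{equation}

\smallskip
{\it Step 4: the exceptional set.}
Let $M:=\max_iG_i^R(R^{-2}1_{Q_7\sm X})$. By Step 1 and Lemma \ref{basic}(a),
\begin{equation}\label{ybound}
|y_i|\le C_0+1+(\Lambda+1)M.
\end{equation}
Set $v_i:=|w_i|+(|e_i|-1)^+$ and $v:=\max\{v_1,\dots,v_n,(\Lambda+1)M\}$. By \eqref{neg1}, \eqref{costy} and
Lemma \ref{basic}(b),
\begin{equation}\label{vbound}
\|v\|^2+\sum_i\|v_i\|^2\lessapprox\frac mB.
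\end{equation}
We apply \eqref{hot} with $\lambda=|\nabla v|^2dx$ and $\vartheta=1$. The mean of $v$ at the root is
$\lesssim m^{1/2}$. Along the branch leading to a leaf which is not excluded by \eqref{hot}, the increment
of the mean at level $j$ is, by Lemma \ref{treelem}(c),
$$
\lesssim B^{N-1}\min\{r_j^{1/2},\ r_j^{1-N/2}m^{1/2}\}\le B^{N-1}m^{1/(2N-2)}\le B^{-2}.
$$
Thus $(v)_{X_x}\le1/B$, except for leaves of total weight $\lessapprox m/B$. By Lemma \ref{hide}(b) there is
$t\in\,]1,2[$ such that
\begin{equation}\label{Ebound}
E:=E_0\cup\{v>t\}\quad\mbox{satisfies}\quad[E]\lessapprox\frac mB.
\end{equation}

\smallskip
{\it Step 5: the competitors.}
For $1\le i\le n$, by \eqref{coarea} we can choose $s_i\in\,]1,2[$ such that $E_i:=\{v_i>s_i\}$ satisfies
$\hn(\partial^*E_i\sm\Gamma_i)+|E_i|\lesssim\|v_i\|^2$. We define
$$
\tilde w_i:=w_i+\Theta_i^Le_i+(u_i-y_i-\Theta_i^Le_i)1_{E_i}\in\Ws.
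$$
By \eqref{sets}, $\int_{E_i}|\nabla u_i|^2\lesssim\|v_i\|^2$. Testing the equation of $y_i$ with
$\min\{v_i,1\}^2y_i$ gives $\int_{E_i}|\nabla y_i|^2\lesssim\|v_i\|_R^2\lessapprox\|v_i\|^2$. By
\eqref{neg2}, \eqref{costy} and \eqref{vbound} we obtain
\begin{equation}\label{final}
\sum_i\Big(\int|\nabla\tilde w_i|^2+\hn(S_{\tilde w_i}\sm\Gamma_i)\Big)\lessapprox\frac mB.
\end{equation}
Since $u_i=\psi_i$ where $\Theta_i\ne0$, we have
\begin{equation}\label{comp}
u_i-\tilde w_i=(y_i-w_i)+(1-\Theta_i^L)(u_i-y_i)(1-1_{E_i}).
\end{equation}

We claim that this function has an approximate limit at $\hn$-a.e. $x\in\Sigma_i\cap Y\sm E^{(1)}$. By
\eqref{costy}, $y_i-w_i$ has one. The complement of $E$ has positive upper density at $x$. On this
complement $|w_i|\le2$ and, by \eqref{ybound}, $|y_i|\le C_0+3$. So the limit has modulus at most $C_0+5$,
and $|y_i-w_i|\le C_0+6$ on a subset of $Q_5$ with density one at $x$. At the points of this subset which
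lie outside $E_i$ we have $|w_i|\le2$ and $|e_i|\le3$. Hence $|\Phi(u_i)|\le C_0+11=\Lambda-1$ and
$\Theta_i=1$ there. The last term in \eqref{comp} thus vanishes on a set with density one at $x$, and the
claim follows.

We now use $\tilde w_i$ in \eqref{M} and sum over $i$. By \eqref{final} and \eqref{hyp},
$$
\hn(\Gamma\cap Y\sm E^{(1)})\le\sum_i\hn(\Sigma_i\sm S_{u_i-\tilde w_i})\lessapprox\frac mB.
$$
Lemma \ref{hide}(a) and \eqref{Ebound} then give $m\le L^Cm/B$. Since $B\ge m^{-\beta}$ and
$L=\lceil\log^2m\rceil$, this is impossible for $m$ small, and Theorem \ref{key} is proved. \qed

\section{A final remark}

A preexisting compact crack $K_0$ with $\hn(K_0)<\infty$ can be allowed. If $K_0\subseteq\Gamma(0)$ and
$S_z$ is replaced by $S_z\cup K_0$ in condition (b), then Lemma \ref{steps} holds with $\Gamma_0=K_0$. The
rest of the argument applies to cubes which do not meet $K_0$, so that Theorem \ref{main} remains true.

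Two questions are not answered by our method. The constant $m_0$ of Theorem \ref{key} depends on $q$, and
for this reason we do not reach a bound $c\,r^{N-1}$ in Theorem \ref{density}, as is done in the plane in
\cite{BG}. Moreover Lemma \ref{thin} relies on the maximum principle, so the proof is confined to scalar
displacements.

\end{document}
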